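\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\R}{\mathbb R}

\title{Converging and reflected self-similar shock waves:\\ existence and uniqueness for every adiabatic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Guderley's converging/diverging shock wave exists and is unique for every adiabatic exponent $\ga>1$, in cylindrical and spherical symmetry. Exactly one similarity exponent gives a monotone collapsing profile, and no smaller exponent gives a collapsing profile at all. After the collapse, the flow continues with one outgoing shock of positive strength. This is the only locally bounded self-similar entropy continuation: neither the number of shocks nor the behaviour at the centre is prescribed. Existence was known for $\ga\le3$, and uniqueness, in a narrower class, for $\ga$ up to about $1.7$.
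\end{abstract}

\tableofcontents

\section{Introduction}

A strong shock wave travelling towards an axis or a centre of symmetry accelerates, arrives with infinite speed, and is then reflected. Guderley \cite{Gud} described both stages by a self-similar solution of the Euler equations; see also \cite{BK,CF,Laz}. Its similarity exponent is the eigenvalue of a nonlinear ODE problem, and the position of the reflected shock is a second eigenvalue. Lazarus \cite{Laz} concluded from numerical computations that the standard exponent exists for every perfect gas. The first rigorous constructions are due to Jang, Liu and Schrecker, who treated the collapse in \cite{JLS1} and the reflection in \cite{JLS2}, for adiabatic exponents $\ga\in(1,3]$. Here we remove the restriction on $\ga$ and prove that both eigenvalues are unique.

With $m=1$ for cylindrical and $m=2$ for spherical flow, the Euler equations are
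\begin{equation}\label{euler}
\begin{aligned}
\rho_t+r^{-m}(r^m\rho u)_r&=0,\\
(\rho u)_t+r^{-m}(r^m\rho u^2)_r+p_r&=0,\\
\Big(\frac{\rho u^2}2+\frac p{\ga-1}\Big)_t+r^{-m}\Big(r^mu\Big(\frac{\rho u^2}2+\frac{\ga p}{\ga-1}\Big)\Big)_r&=0.
\end{aligned}
\end{equation}
We write $p=\rho c^2/\ga$, where $c$ is the sound speed. For $\la>1$ we consider flows of the form
\begin{equation}\label{ansatz}
x=\frac t{r^\la},\qquad u=-\frac{r^{1-\la}}\la\frac{V(x)}x,\qquad c=-\frac{r^{1-\la}}\la\frac{C(x)}x,\qquad \rho=R(x).
\end{equation}
Throughout the paper,
\[
n=m+1,\quad \mu=\la-1,\quad k=\frac\mu\ga,\quad \al=\frac{\ga-1}2,\quad h=\frac{\ga+1}2,\quad U=1+V.
\]
(In the notation of \cite{JLS1,JLS2}, $k=mz$.) For smooth flows, \eqref{euler} reduces to the standard system \cite{Laz,JLS2}
\begin{equation}\label{ode}
\la xD\,V'=-G,\qquad \la xD\,C'=-F,
\end{equation}
together with $\la x(RU)'=nRV$, where $D=U^2-C^2$ and
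\[
G=C^2(nV+2k)-VU(\la+V),\qquad F=C\Big(C^2\Big(1+\frac kU\Big)-U(\la+V)-\al V(mU-\mu)\Big).
\]
An informal version of our result is the following.

\begin{theorem}
Let $\ga>1$ and $m\in\{1,2\}$. The Guderley collapsing shock exists, and its similarity exponent is unique. It extends to a weak solution for all $t\in\R$, which for $t>0$ has a single outgoing shock. No other locally bounded self-similar entropy solution continues it.
\end{theorem}

The uniqueness statements of \cite{JLS1,JLS2} hold for $\ga$ below a threshold $\ga_\star\approx1.7$. For the reflection, they also assume that the flow is piecewise smooth, has one shock, and follows a prescribed trajectory to the centre. That no other jump leads to a global flow is recorded in \cite{JLS2} as an expectation, following \cite{Laz,JT}. We prove it for all $\ga>1$.

Jenssen and Tsikkou \cite{JT} showed that the Guderley flows are weak solutions across the centre, relying on numerical evidence for their existence and for an upper bound on $\la$. More recently, the converging shock has been shown to arise from shock-free data \cite{CSV} and to be nonlinearly stable in spherical symmetry for $\ga\le\frac53$ \cite{Cia}. Chen, Cialdea, Shkoller and Vicol \cite{CCSV} continued a different, smooth implosion by a reflected shock, for $\ga\le3+2\sqrt2$. The presence of a reflected shock is not automatic: it can fail when the initial density is not constant \cite{MS}.

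\subsection{Collapsing profiles and their continuation}

The incoming shock lies at $x=-1$ and moves into gas with $(V,C,R)=(0,0,1)$. Across a shock, with $-$ denoting the state ahead and $+$ the state behind, the Rankine--Hugoniot and Lax conditions are
\begin{equation}\label{RH}
hU_+=\al U_-+\frac{C_-^2}{U_-},\quad C_+^2+\al U_+^2=C_-^2+\al U_-^2,\quad R_+U_+=R_-U_-,\quad C_-^2<U_-^2.
\end{equation}
Behind the incoming shock, $(V,C)$ therefore equals $P_1=\big(-\frac2{\ga+1},\frac{\sqrt{2\ga(\ga-1)}}{\ga+1}\big)$. Finiteness of the flow at $t=0$ requires $(V,C)(0)=P_0=(0,0)$.

\begin{definition}
A \emph{collapsing profile} is a Lipschitz curve $(V,C):[-1,0]\to\R^2$ from $P_1$ to $P_0$ that solves \eqref{ode} wherever $DU\ne0$. It is \emph{monotone} if $V$ is strictly increasing and $C$ is strictly decreasing.
\end{definition}

\begin{definition}\label{def:cont}
An \emph{entropy continuation} of a collapsing flow is a distributional solution of \eqref{euler} on $\R\times(0,\infty)$, of the form \eqref{ansatz} with the same $\la$, that agrees with the collapsing flow for $t<0$ and has the following properties.
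\begin{itemize}
\item The functions $\rho\ge0$, $u$ and $c\ge0$ are measurable and locally bounded on $\R\times(0,\infty)$.
\item With $S=\log(p\rho^{-\ga})$, and $\rho S=0$ where $\rho=0$, the function $\rho S$ is locally integrable in $\{t>0,\ r>0\}$ and satisfies $(r^m\rho S)_t+(r^m\rho uS)_r\ge0$ there.
\end{itemize}
\end{definition}

Definition~\ref{def:cont} allows vacuum and imposes no condition at $r=0$. We denote by $\Gamma_\infty$ the trajectory of \eqref{ode} that tends to $P_\infty=(-2k/n,-\infty)$ as $x\to\infty$; it is constructed in Section~\ref{sec:jump}.

\begin{theorem}\label{main}
Let $\ga>1$ and $m\in\{1,2\}$.
\begin{itemize}
\item[(i)] There is exactly one $\la>1$, denoted $\la_{std}$, for which a monotone collapsing profile exists. This profile is unique and analytic, and $\la_{std}<1+\frac m2$. For $1<\la<\la_{std}$ there is no collapsing profile, monotone or not.
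\item[(ii)] For $\la=\la_{std}$, the profile extends analytically to a maximal interval $[-1,x_s)$ with $0<x_s<\infty$. There is exactly one $x_H\in(0,x_s)$ at which the jump \eqref{RH} lands on $\Gamma_\infty$. The resulting flow is an entropy continuation whose shock has positive strength, and it is a weak solution of the Euler equations on all of $\R\times\R^n$. Its density is bounded, and positive for $r>0$. For fixed $t>0$, as $r\to0$,
\[
\frac ur\to\frac{2k}{n\la t},\qquad\rho\to0,\qquad p\to p_0\,t^{-2\mu/\la},\quad p_0>0.
\]
\item[(iii)] Every entropy continuation agrees almost everywhere with the one in (ii).
\end{itemize}
\end{theorem}

\begin{remark}
The profiles of \cite{JLS1} are monotone, so our $\la_{std}$ is theirs when $\ga\le3$. A selection criterion is needed in (i), since Lazarus \cite{Laz} finds numerically whole intervals of exponents with non-analytic profiles. Part (i) gives two criteria that select the same exponent: monotonicity of the profile, and minimality of $\la$. We do not classify the non-monotone profiles with $\la\ge\la_{std}$, and we claim nothing about continuations that are not self-similar.
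\end{remark}

\begin{remark}
Some restriction on the dimension is necessary. In Appendix~\ref{app:dim} we show that (i) is false for $m\ge4$ and large $\ga$. We do not treat $m=3$.
\end{remark}

The overall scheme is that of \cite{JLS1,JLS2}: shoot from the sonic point, control the trajectory by barriers, and intersect its jump locus with $\Gamma_\infty$. The proofs, however, use no result of those papers and no numerical computation. The main new tool is the Bernoulli function $B=C^2+\al U^2$. Its conservation across shocks is classical. The point here is that its differential equation has no sonic singularity, holds for weak solutions, and makes $B$ increase for all $x>0$.

Section~\ref{sec:plane} introduces $B$ and a family of linear barriers. In Section~\ref{sec:collapse} we find $\la_{std}$ by showing that the shooting function is monotone wherever it can take the required value. Section~\ref{sec:max} continues the profile through the origin up to the sonic line. In Section~\ref{sec:jump} we use $B$ as a coordinate; the jump locus is then a decreasing graph and $\Gamma_\infty$ an increasing one. Section~\ref{sec:weak} treats general entropy solutions, and Section~\ref{sec:proof} completes the proof.

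\section{Basic structure of the phase plane}\label{sec:plane}

For $U>0$ we use the coordinates
\[
\xi=-\frac VU=\frac1U-1,\qquad q=\frac{C^2}{U^2},\qquad\text{and write } s=q-1 .
\]
The flow is supersonic for $q<1$ and subsonic for $q>1$. The point $P_0$ remains the origin, and $P_1$ becomes $(\xi_1,q_1)=(1/\al,\ga/\al)$. Define
\[
\Pi=k(1+\xi)(2+\ga\xi)-m\xi,\qquad N=n\xi-2k(1+\xi),\qquad K=1+n\xi-k(1+\xi),
\]
and $\Lambda=K-hN=\la+(\mu-n\al)\xi$. Set
\begin{equation}\label{XY}
\begin{aligned}
X&=sN-\Pi=qN-\xi(\la+\mu\xi),\\
Y&=sK-h\Pi=hX+s\Lambda,\\
H&=Y-X=s\big(1+k(1+\xi)\big)-\al\Pi .
\end{aligned}
\end{equation}
Substitution gives $G=-U^3X$, $F=CU^2H$ and $D=-U^2s$. Away from the sonic line, \eqref{ode} is therefore equivalent to
\begin{equation}\label{sys}
\dot\xi=(1+\xi)X,\qquad\dot q=2qY,\qquad(\log|x|)^{\cdot}=\la s,
\end{equation}
where a dot denotes differentiation in an auxiliary time $\tau$. Note that $(\log C^2)^\cdot=2H$.

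On the sonic line $X=-\Pi$, so a Lipschitz solution of \eqref{ode} can reach it only at a root of $\Pi$. A number $\si>0$ is a root exactly when
\begin{equation}\label{ksigma}
k=k(\si):=\frac{m\si}{(1+\si)(2+\ga\si)} .
\end{equation}
In that case $\Pi=\mu(\xi-\si)(\xi-\bar\si)$ with $\bar\si=2/(\ga\si)$. The smaller root corresponds to the points $P_8,P_9$ of \cite{Laz,JLS2}, and the larger to $P_6,P_7$. We use $\si$ as the parameter in place of $\la$, which allows both cases to be treated together.

From now on $\Pi$ has a root $\si\in(0,\xi_1]$. Since $(\ga-1)\si\le2$, we have $(1+\si)(2+\ga\si)>2\ga\si$. Hence
\begin{equation}\label{basic}
k<\mu<\frac m2\le1,\qquad N'>0,\qquad N(\si)=\si(\la+\mu\si)>0,\qquad K\ge1-k>0\ \text{ for }\xi\ge0 .
\end{equation}

\begin{lemma}\label{lem:B}
The function $B=C^2+\al U^2=(q+\al)U^2$ satisfies $\dot B=sE$, that is, $\la xB'=E$, where
\begin{equation}\label{E}
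\begin{aligned}
E&=2C^2\Big(1+\frac kU\Big)+2\al V(\la+V)\\
&=2(B-\al)\Big(1+\frac kU\Big)+2\al(1-U)\Big(1-\mu+k+\frac kU\Big).
\end{aligned}
\end{equation}
We have $B=\al$ at $P_0$ and at $P_1$, and $E>0$ at every point other than $P_0$ with $B\ge\al$ and $U>0$.
\end{lemma}

\begin{proof}
By \eqref{XY},
\[
\dot B=2U^2(qH-\al X)=2sU^2\big(q(1+k/U)-\al(N+\Pi)\big),
\]
and $U^2(N+\Pi)=-V(\la+V)$. This gives the first formula, and the second follows from $C^2=B-\al U^2$. For the sign, use the first formula if $U\ge1$, and the second together with $\mu<1$ if $U<1$.
\end{proof}

\begin{lemma}\label{lem:ray}
On the ray $\xi=\si q$ we have $(\xi-\si q)^\cdot=-\xi s\,\ell(\xi)$, where $\ell$ is affine. It is positive on $[0,\xi_1]$ provided that
\begin{equation}\label{raycond}
\ell(0)=\la-\frac{2k}\si=1-\frac m{1+\si}\,\frac{2-\ga\si}{2+\ga\si}>0 .
\end{equation}
This condition holds if $m=1$ or $\ga\si\ge1$.
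\end{lemma}

\begin{proof}
On the ray, $X=q\big(N-\si(\la+\mu\xi)\big)$, and the bracket is affine in $\xi$ and vanishes at $\xi=\si$. Thus $X=\nu\xi s$, with $\nu=\la+2k/\si=1+m/(1+\si)$. It follows that
\[
(\xi-\si q)^\cdot=(1+\xi)X-2\xi(hX+s\Lambda)=-\xi s\,\ell,\qquad\ell=2\Lambda+\nu(\ga\xi-1).
\]
Since $\al/h=1/(1+\xi_1)\le1/(1+\si)$,
\[
\frac\al h\,\ell(\xi_1)=2\mu+\nu-\frac{2m\al}h\ge2\la-\nu=\ell(0).
\]
The last assertion is immediate from \eqref{raycond}.
\end{proof}

\section{The collapsing solution}\label{sec:collapse}

\subsection{The trajectory through the sonic point}

Let $\si\in(0,\xi_1]$, $k=k(\si)$ and $\beta=-\Pi'(\si)=k(2/\si-\ga\si)$. In the variables $(\eta,s)$ defined by $\xi=\si+\eta s$, system \eqref{sys} is polynomial and has the form
\begin{equation}\label{blow}
\dot\eta=-Q(\eta)+O(s),\qquad\dot s=s\big(e(\eta)+O(s)\big),
\end{equation}
where
\[
e(\eta)=2\big(h\beta\eta+K(\si)\big),\qquad Q(\eta)=\eta\,e(\eta)-(1+\si)\big(\beta\eta+N(\si)\big).
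\]

\begin{lemma}\label{lem:local}
The polynomial $Q$ has exactly one root $\eta_\si$ in $[0,\frac{1+\si}2]$. This root lies in the interior, and $Q'(\eta_\si)>0$, $e(\eta_\si)>0$. There is an invariant curve $\xi=\si+s\,\eta(s,\si)$ through $(\si,1)$, analytic in $(s,\si)$, with $\eta(0,\si)=\eta_\si$.

Suppose that an orbit tends to $(\si,1)$, and that along it $\xi-\si$ and $C^2-(1+\si)^{-2}$ both have the sign of $s\neq0$. Then the orbit is one of the two halves of this curve.
\end{lemma}

\begin{proof}
We have $Q(0)<0$ and
\[
Q\Big(\frac{1+\si}2\Big)=(1+\si)\Big[1+\frac{k(1+\si)}2\Big(2+\frac{2\al}\si-\ga\al\si\Big)\Big]>0,
\]
because $\al\si\le1$ gives $2+2\al/\si-\ga\al\si\ge1-2\al+2\al^2>0$. As $Q$ has degree at most two, there is exactly one root in between, and $Q'>0$ there. Moreover,
\[
2e-Q'=2K(\si)+(1+\si)\beta=(1+\si)(m+2-\mu)>0,
\]
so $e(\eta_\si)>0$. Hence $(\eta_\si,0)$ is a hyperbolic saddle of \eqref{blow}, with stable manifold in $\{s=0\}$. Its unstable manifold is a graph over $s$, analytic in $s$ and in the parameter $\si$.

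For an orbit as in the statement, the two sign conditions give $0<\eta\le\frac{1+\si}2+o(1)$. Its limit set in the $(\eta,s)$-plane is a compact invariant subset of $[0,\frac{1+\si}2]\times\{0\}$, and so it is the saddle. Since $s\ne0$, the orbit lies on the unstable manifold.
\end{proof}

Let $\Gamma_\si^+$ and $\Gamma_\si^-$ be the halves with $s>0$ and $s<0$, continued forward in $\tau$.

\begin{lemma}\label{lem:mono}
Let $\si\in(0,\xi_1)$. While $0<\xi\le\xi_1$, both $X$ and $H$ have the sign of $s$ on $\Gamma_\si^\pm$. The orbit $\Gamma_\si^+$ reaches $\xi=\xi_1$ at a finite height $q=\Phi(\si)$. The function $\Phi$ is $C^1$, and $\Phi(\si)\to1$ as $\si\to\xi_1$.

If \eqref{raycond} holds, then $\xi<\si q$ on $\Gamma_\si^+\cap\{\xi\le\xi_1\}$, $\xi>\si q$ on $\Gamma_\si^-$, and $\Gamma_\si^-$ tends to $P_0$.
\end{lemma}

\begin{proof}
Near the sonic point,
\[
X=\frac{\eta_\si e(\eta_\si)}{1+\si}\,s+O(s^2),\qquad H=\Big(\frac12-\frac{\eta_\si}{1+\si}\Big)e(\eta_\si)\,s+O(s^2),
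\]
so the signs are correct initially. From \eqref{XY} we compute
\[
\dot H=(\mathcal P+2H)X+2q\big(1+k(1+\xi)\big)H,\qquad
\mathcal P=2+m\al(1-\xi)+(1+\xi)\big(kq+\mu(1-\al)\big).
\]
Let $0\le\xi\le1/\al$. If $\al\le1$, then $\mathcal P\ge2-m+m\al>0$. If $\al>1$, then $\mu(1+\xi)<m$, and so $\mathcal P\ge2$. Thus, while $X$ and $H$ have the same sign, $|H|$ increases whenever it is small. In particular $H$ can neither vanish nor tend to zero. At a first zero of $X$ we would have $qN=\xi(\la+\mu\xi)>0$, so $\dot X=2qNH$ would have the sign that $X$ had before. This is impossible.

Consequently $\xi$ and $q$ increase on $\Gamma_\si^+$ and decrease on $\Gamma_\si^-$. Neither orbit can tend to an equilibrium with $q>0$, since $H=0$ there. For $\si\le\xi\le\xi_1$, the derivative $d\log q/d\xi=2Y/((1+\xi)X)$ is bounded when $q$ is large. Hence $\Gamma_\si^+$ crosses $\xi=\xi_1$ transversally at a finite height. The properties of $\Phi$ follow from Lemma~\ref{lem:local}.

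Assume \eqref{raycond}. Comparing \eqref{blow} with Lemma~\ref{lem:ray} gives
\begin{equation}\label{Qsigma}
Q(\si)=\si\ell(\si)>0 .
\end{equation}
Therefore $\eta_\si<\si$, and the two inequalities hold near the sonic point. They persist by Lemma~\ref{lem:ray}. In particular $\xi>0$ on $\Gamma_\si^-$, and this orbit tends to the only equilibrium with $q=0$ and $\xi\ge0$, which is $P_0$.
\end{proof}

\subsection{Uniqueness of the exponent}

We must solve $\Phi(\si)=q_1$. Define $\si_0$ by $(1+\si_0)^2=h/\al$. Then $1/\ga<\si_0<\xi_1$, and the sonic point $(\si,1)$ has $B\ge\al$ exactly when $\si\le\si_0$.

\begin{proposition}\label{prop:shoot}
There is $\si_*\in(\si_0,\xi_1)$ such that $\Phi>q_1$ on $(0,\si_*)$, $\Phi(\si_*)=q_1$, and $\Phi<q_1$ on $(\si_*,\xi_1)$.
\end{proposition}

\begin{proof}
If $\si\le\si_0$, then $B$ increases along $\Gamma_\si^+$ by Lemma~\ref{lem:B}. So $B>\al$ at $\xi=\xi_1$, which means that $\Phi(\si)>q_1$. Since $\Phi\to1<q_1$ as $\si\to\xi_1$, it remains to prove that $\Phi'<0$ on $(\si_0,\xi_1)$.

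\emph{Step 1: the variational equation.} Let $a=1/(1+\si)$ and $b=1/(1+\bar\si)$ be the values of $U$ at the roots of $\Pi$. Then
\begin{equation}\label{ab}
\mu=mab,\qquad k=\tfrac m2(1-a)(1-b),\qquad\ga(1-a)(1-b)=2ab .
\end{equation}
On $\Gamma_\si^+$ we regard $w=\log(U/a)$ as a function of $q$. With $y=a/U-1>0$, it solves
\[
\frac{dw}{dq}=\Psi(w,q;a):=-\frac M{2q(hM+sL)},
\]
where
\[
M=UX=s\big(n(1-U)-2k\big)-my(b-U),\qquad L=U\Lambda=U+\mu-n\al(1-U).
\]
Let $\delta=a\,\partial_a$, taken at fixed $w$, $q$, $\ga$. Then $\delta U=U$, $\delta y=0$, and
\[
\delta b=-\frac{b(1-b)}{1-a},\qquad\kappa:=\delta k=\tfrac m2(1-b)(b-a),\qquad\delta L=(1+n\al)U+\ga\kappa .
\]
We obtain
\[
\delta\Psi=\frac{sT}{2q(UY)^2},\qquad T=M\,\delta L-L\,\delta M=sT_1+myT_2,
\]
with
\begin{equation}\label{T12}
T_1=\big(n+(m-1)k\big)U+\kappa\big(n-(m-1)U\big),\qquad T_2=(U-b)\,\delta L+(\delta b-U)L .
\end{equation}
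Since $\ga\si>1$, Lemma~\ref{lem:mono} gives $\xi<\si q$, which is the inequality $s>y/(1-a)$. By Lemma~\ref{lem:poly}, $T_1$ and $T_1+m(1-a)T_2$ are positive for $\al/h\le U\le a$. Hence $T>0$ on $\Gamma_\si^+\cap\{\xi\le\xi_1\}$.

\emph{Step 2: integration from the sonic point.} The variation $\phi=a\,\partial_aw(q;a)$ of the solution satisfies $\phi_q=\Psi_w\phi+\delta\Psi$, and $\phi=O(s)$ by Lemma~\ref{lem:local}. From \eqref{blow}, $d\xi/dq=\eta-Q(\eta)/e(\eta)+O(s)$. Along $\Gamma_\si^+$ this gives
\[
\Psi_w=\frac{1-\theta}s+O(1),\qquad\theta=\frac{Q'(\eta_\si)}{e(\eta_\si)}>0 .
\]
The integrating factor $I=\exp(-\int\Psi_w\,dq)$ is thus comparable to $s^{\theta-1}$, so $I\phi\to0$ as $s\to0$. Since $(I\phi)_q=I\,\delta\Psi>0$, we conclude that $\phi>0$.

At fixed $q$, the value $U=ae^w$ therefore has positive derivative in $a$; equivalently, $\partial_\si\xi>0$. As $\partial_q\xi>0$ on $\Gamma_\si^+$, we get $\Phi'=-\partial_\si\xi/\partial_q\xi<0$.
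\end{proof}

We set $\la_{std}=1+\ga k(\si_*)$, and fix $\la=\la_{std}$ in Sections~\ref{sec:max}--\ref{sec:weak}. Since $\ga\si_*>1$, all conclusions of Lemma~\ref{lem:mono} hold for $\si_*$. By \eqref{blow}, $d\log|x|/ds=\la/(e+O(s))$, so $x$ is an analytic parameter across the sonic point. With the normalisation $x=-1$ at $P_1$, the curve $\Gamma_{\si_*}^+\cup\{(\si_*,1)\}\cup\Gamma_{\si_*}^-$ gives an analytic solution of \eqref{ode} with $V$ strictly increasing and $C$ strictly decreasing. It tends to $P_0$ as $x\to0^-$, because $(\log|x|)^\cdot\to-\la$. We write $x_c\in(-1,0)$ for its sonic point.

\section{Continuation through the origin and maximal extension}\label{sec:max}

\begin{lemma}\label{lem:origin}
The profile extends analytically through $x=0$, with $(V,C)=(v_1,-c_1)x+O(x^2)$ and $v_1,c_1>0$.
\end{lemma}

\begin{proof}
Near $P_0$, the vector $Z=(V,C)$ solves $xZ'=Z+f(Z)$, where $f$ is analytic and vanishes to second order. Hence $Z=O(|x|^{3/4})$ as $x\to0^-$, and $(Z/x)'=f(Z)/x^2$ is integrable. So $\tilde Z=Z/x$ has a limit $(v_1,-c_1)$. The equation $\tilde Z'=f(x\tilde Z)/x^2$ is analytic at $x=0$, which gives the extension.

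Since $V<0<C$ for $x<0$, we have $v_1,c_1\ge0$. The set $\{\tilde Z_2=0\}$ is invariant, so $c_1>0$. If $v_1=0$, the terms of order $x^2$ in \eqref{ode} give
\begin{equation}\label{v1zero}
\xi/q\to2k/\la\quad\text{as }x\to0 .
\end{equation}
But $2k/\la<\si_*$ by \eqref{raycond}, whereas $\xi>\si_*q$ for $x_c<x<0$. Thus $v_1>0$.
\end{proof}

For small $x>0$ we now have $\xi<0<q$ and $B>\al$. Let $\si_-=\min\{\si_*,\bar\si_*\}$, so that $\Pi>0$ for $\xi<\si_-$.

\begin{proposition}\label{prop:max}
The solution extends to an interval $(0,x_s)$, $x_s<\infty$, on which $q$ increases strictly from $0$ to $1$ and $B$ increases strictly from $\al$ to a value $B_s$. As $x\to x_s$, $\xi$ tends to a limit $\xi_s\in(-1,\si_-)$. In particular $\Pi(\xi_s)>0$ and $B_s>h/(1+\si_-)^2$.
\end{proposition}

\begin{proof}
The monotonicity of $B$ follows from Lemma~\ref{lem:B}. We claim that $Y<0$, and that $X/Y$ and $s/Y$ are bounded, in the strip
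\[
-1\le\xi<\si_-,\qquad0\le q\le1 .
\]
For $\xi\ge0$ this follows from $Y=-h\Pi-|s|K$ and \eqref{basic}. For $-1\le\xi\le0$, the function $Y$ is affine in $q$ and negative at $q=1$. At $q=0$,
\[
Y=-(1+\xi)+m\al\xi-\mu(1+\xi)(1+h\xi)\le-(1+\xi)+\al\xi\big(m-\mu(1+\xi)\big)<0 .
\]
The claim follows by compactness.

As long as $\xi<\si_-$, the variable $q$ thus increases with $x$, and both $\log(1+\xi)$ and $\log x$ are Lipschitz functions of $\log q$. It remains to show that $\xi$ stays below $\si_-$ for $q<1$, and that its limit $\xi_s$ is also smaller than $\si_-$. We distinguish two cases.

\emph{Case I: $m=1$ or $\si_*\le4$.} Condition \eqref{raycond} holds for the root $\si_-$. This is clear if $m=1$ or $\si_-=\si_*$. Otherwise $\ga\si_*<\si_*+2\le6$ gives $\si_-=2/(\ga\si_*)>\frac13$, and
\[
\ell(0)=1-\frac2{1+\si_-}\,\frac{\si_*-1}{\si_*+1}>1-\frac32\cdot\frac35>0 .
\]
Since $\tau$ decreases as $x$ increases, Lemma~\ref{lem:ray} shows that the inequality $\xi<\si_-q$ persists. So the solution reaches $q=1$, and $\xi_s\le\si_-$.

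Suppose that $\xi_s=\si_-$, and use \eqref{blow} at $\si=\si_-$. The orbit approaches the equilibrium as $\tau\to-\infty$. Along it $\eta=(\xi-\si_-)/s$ exceeds $\si_-$, and $\eta$ is bounded because $d\xi/dq$ is. Here $\beta\ge0$, so $Q$ is convex. From $Q(0)<0$ and \eqref{Qsigma} we get $Q\ge Q(\si_-)>0$ on $[\si_-,\infty)$. Then \eqref{blow} forces $\eta\to\infty$ as $\tau\to-\infty$, a contradiction.

\emph{Case II: $m=2$ and $\si_*>4$.} Now $\ga<\frac32$ and $k<\frac4{15}$. We use a variant of the barrier $V=-C(1+C)$ of \cite{JLS2}, on both sides of the collapse at once. Let
\[
\chi=C/U,\qquad\psi=\xi/\chi-\chi .
\]
By Lemma~\ref{lem:origin}, $\psi$ is analytic through $x=0$. From \eqref{sys},
\[
\psi'=\frac\chi{\la xs}\,\mathcal F,\qquad
\mathcal F=2\xi-k(1+\xi)(2+\xi)-\al(\psi+\chi)^2\big(2-\mu(1+\xi)\big)-Y,
\]
and the factor $\chi/(\la xs)$ is positive for $x>x_c$, including $x=0$.

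We have $\psi(x_c)=\si_*-1>1$. Suppose that $\psi$ first equals $1$ at some later point with $q<1$, so that $\xi=\chi(1+\chi)$ there. If $x\ge0$, then $-1<\chi\le0$. If $x<0$, then $\xi>\si_*\chi^2$ gives $0<\chi<\frac13$. At this point
\[
\mathcal F=(1+\chi)\,f_1+\al k(1+\xi)\big[2+(\ga+2)\xi+\ga(1+\chi)^2\big],
\]
where
\[
f_1=(2-\ga)(1+2\chi)-3\chi^3-k(1-\chi^3).
\]
The square bracket is positive because $\xi\ge-\frac14$. For $-1<\chi\le-\frac12$,
\[
f_1\ge1+2\chi-3\chi^3-k(1-\chi^3)=(1-\chi)K\ge(1-\chi)\frac{1-3k}4>0 .
\]
For $-\frac12\le\chi\le\frac13$,
\[
f_1\ge\frac7{30}+\chi-\frac{41}{15}\chi^3\ge\frac7{30}-\frac23\sqrt{\frac5{41}}>0,
\]
where the last inequality is $49\cdot41>2000$. Hence $\psi'>0$, a contradiction.

So $\psi>1$ throughout. For $x>0$ this means $\xi<\chi(1+\chi)<0$, and therefore $\xi_s\le0<\si_-$.
\end{proof}

\section{The jump locus and the reflected shock}\label{sec:jump}

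Let $\zeta=1/q$, so that $1/s=\zeta/(1-\zeta)$. In the subsonic region,
\begin{equation}\label{inf}
\la x\xi'=(1+\xi)\Big(N-\frac\Pi s\Big),\qquad\la x\zeta'=-2\zeta\Big(K-\frac{h\Pi}s\Big).
\end{equation}
Let $\xi_\infty=2k/(n-2k)$ be the root of $N$. By \eqref{basic}, $0<\xi_\infty<\si_-$. The point $(\xi,\zeta)=(\xi_\infty,0)$, which is $P_\infty$, is a saddle of \eqref{inf} with eigenvalues $n$ and $-2K(\xi_\infty)$. We define $\Gamma_\infty$ as the branch of its stable manifold with $\zeta>0$, continued backwards in $\tau$. It is parametrised by $x$ up to a constant factor.

\begin{lemma}\label{lem:inner}
We have $\xi<\si_-$ on $\Gamma_\infty$, and $\Gamma_\infty$ is the graph of a continuous, strictly increasing function $q=q_\infty(B)>1$ on an interval $(B^\circ,\infty)$. Either $B^\circ<\al$, or $B^\circ=h/(1+\si_-)^2$ and $q_\infty(B)\to1$ as $B\to B^\circ$.
\end{lemma}

\begin{proof}
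At $P_\infty$ the stable manifold has slope
\[
\frac{d\xi}{d\zeta}=\frac{(1+\xi_\infty)\Pi(\xi_\infty)}{n+2K(\xi_\infty)}>0 .
\]
For large $\tau$, the orbit therefore lies in the region
\[
\xi_\infty<\xi<\si_-,\qquad q>1,\qquad X<0<Y .
\]
Suppose that it leaves this region as $\tau$ decreases. The exit point is not an equilibrium, and it satisfies $\xi>\xi_\infty$ and $sN\le\Pi\le sK/h$. These inequalities show that $s=0$ if and only if $\Pi=0$, in which case the point would be an equilibrium. So either $X=0<Y$ or $X<0=Y$. In the first case $\dot X=2qNY>0$. In the second,
\[
\dot Y=(1+\xi)X\big(s(n-k)-h\Pi'\big)<0,
\]
since $\Pi'<0$ for $\xi<\si_-$. Both contradict the signs of $X$ and $Y$ at later times.

Thus $q$ and $U$ increase with $\tau$, and so does $B$. As $\tau\to-\infty$, the orbit tends to an equilibrium; let $B^\circ$ be the value of $B$ there. If this equilibrium is sonic, it is $(\si_-,1)$. Otherwise $\dot B=sE$ gives $E=0$ there, and $B^\circ<\al$ by Lemma~\ref{lem:B}.
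\end{proof}

\begin{proposition}\label{prop:jump}
There is exactly one $x_H\in(0,x_s)$ at which the jump \eqref{RH} lands on $\Gamma_\infty$.
\end{proposition}

\begin{proof}
Since $U^2=B/(q+\al)$, the first two conditions in \eqref{RH} are equivalent to
\[
B_+=B_-,\qquad(q_++\al)(q_-+\al)=h^2,
\]
a form of Prandtl's relation \cite{CF}. By Proposition~\ref{prop:max}, the maximal extension is the graph of a continuous, strictly increasing function $q_{out}:[\al,B_s]\to[0,1]$. In both cases of Lemma~\ref{lem:inner} we have $B^\circ<B_s$. So we must solve
\[
\Theta(B):=\big(q_{out}(B)+\al\big)\big(q_\infty(B)+\al\big)=h^2,\qquad\max\{\al,B^\circ\}<B<B_s .
\]
The function $\Theta$ is strictly increasing, so there is at most one solution. At the right endpoint, $\Theta(B_s)>h^2$.

If $B^\circ\ge\al$, then $\Theta\to h\,(q_{out}(B^\circ)+\al)<h^2$ at the left endpoint. If $B^\circ<\al$, the point of $\Gamma_\infty$ with $B=\al$ has $\xi<\si_-<\xi_1$, and so
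\[
\Theta(\al)=\al^2(1+\xi)^2<\al^2(1+\xi_1)^2=h^2 .
\]
In either case there is exactly one solution.
\end{proof}

The next lemma shows that no other subsonic trajectory can fill the region behind the shock.

\begin{lemma}\label{lem:only}
A solution of \eqref{ode} on $[x_0,\infty)$, $x_0>0$, with $U>0$, $q>1$ and $B>\al$ lies on $\Gamma_\infty$.
\end{lemma}

\begin{proof}
Suppose that $\xi\le\xi_\infty$ at some point. Since $N\le0<\Pi$ on $(-1,\xi_\infty]$, \eqref{inf} shows that $\xi$ decreases from then on and tends to $-1$. Then $K\to-m$, and eventually $\la x(\log q)'\le2K\le-m$. This contradicts $q>1$.

Hence $\xi>\xi_\infty$ and $U<1$. By \eqref{E}, $\la xB'\ge2(B-\al)$, so $B\to\infty$ and $C^2\to\infty$. The function $U^2\Pi$ is a polynomial in $U$ and thus bounded, which gives
\[
\frac\Pi s=\frac{U^2\Pi}{C^2-U^2}\to0 .
\]
If $\limsup\xi>\xi_\infty$, then from some point on $N>0$ and $\la x\xi'\ge\frac12(1+\xi)N$. This Riccati inequality forces $\xi$ to blow up at a finite $x$, which is impossible. So $(\xi,\zeta)\to(\xi_\infty,0)$, and the solution lies on the stable manifold.
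\end{proof}

\section{Uniqueness among entropy solutions}\label{sec:weak}

\begin{proposition}\label{prop:weak}
Every entropy continuation follows the maximal extension on $(0,x_H)$, jumps at $x_H$ according to \eqref{RH}, and follows $\Gamma_\infty$ on $(x_H,\infty)$.
\end{proposition}

\begin{proof}
Write $u=r^{-\mu}\hat u(x)$ and $p=r^{-2\mu}\hat p(x)$, and let $\hat e=\frac12R\hat u^2+\hat p/(\ga-1)$. Then $U=1-\la x\hat u$. The equations \eqref{euler} say that, in the sense of distributions,
\begin{equation}\label{J}
\begin{aligned}
J_0&:=RU,&J_0'&=-nR\hat u,\\
J_1&:=RU\hat u-\la x\hat p,&J_1'&=m\hat p-(n-\mu)(R\hat u^2+\hat p),\\
J_2&:=\hat eU-\la x\hat p\hat u,\qquad&J_2'&=-(n-2\mu)(\hat e+\hat p)\hat u .
\end{aligned}
\end{equation}
The right-hand sides are locally bounded, so $J=(J_0,J_1,J_2)$ is locally Lipschitz.

\emph{Step 1: small $x$.} We have $J=(R,R\hat u,\hat e)+O(x)$ and $J_0(0)>0$. The state $(R,\hat u,\hat p)$ is therefore essentially continuous at $x=0$. By the implicit function theorem, it is an analytic function of $(x,J)$ nearby. So \eqref{J} is a regular ODE near $x=0$, and the solution there is the one in Lemma~\ref{lem:origin}.

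\emph{Step 2: two Lipschitz functions.} Where $x>0$ and $J_0>0$, we have $R>0$ and $U>0$. The functions
\[
A:=\ga U+\frac{C^2}U=\ga\Big(1-\frac{\la xJ_1}{J_0}\Big),\qquad B=(\ga-1)\Big(\frac{\la^2x^2J_2}{J_0}+\frac A\ga-\frac12\Big)
\]
are locally Lipschitz there. They satisfy
\begin{equation}\label{roots}
\Delta:=A^2-4hB=U^2s^2,\qquad2hU=A-Us .
\end{equation}
By \eqref{J} and the chain rule, $B'$ and $\Delta'$ are given almost everywhere by continuous functions of $x$ and the state. A smooth solution passes through every state with $q\ne0,1$, so we can read these functions off from \eqref{sys}:
\begin{equation}\label{weakode}
\la xB'=E,\qquad\la x\Delta'=2U^2(2qY-sX)\qquad\text{almost everywhere.}
\end{equation}
By Step 1 and Lemma~\ref{lem:B}, $B$ is strictly increasing and larger than $\al$ as long as $J_0>0$.

\emph{Step 3: there is no vacuum.} Suppose that $J_0$ has a first zero $x_v>0$. Since $\la x(\log J_0)'=n-n/U$, the integral of $1/U$ diverges at $x_v$. By \eqref{E}, $E\ge2k(B-\al)/U$ where $U\le1$, and $E>0$ elsewhere. Hence $B\to\infty$ as $x\to x_v$, contrary to the local boundedness of $u$ and $c$. So $J_0>0$ on $(0,\infty)$.

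\emph{Step 4: the entropy condition.} Where $\Delta>0$, \eqref{roots} leaves two possible states, one supersonic and one subsonic, each a locally Lipschitz function of $x$. They have the same $J$, so they are related by \eqref{RH}. The subsonic one has strictly larger entropy \cite{CF}. For $\hat S=\log(\hat pR^{-\ga})$, the entropy inequality reads
\[
(J_0\hat S)'\ge R\hat u\,(2\mu-n\hat S),
\]
and the right-hand side is locally integrable. Thus $\hat S$ has finite essential one-sided limits everywhere, and it can only jump upwards.

It follows that, on each side of a point with $\Delta>0$, only one of the two states occurs nearby. The solution is classical there, and it can only jump from the supersonic to the subsonic state. So if $x^\sharp\le\infty$ is the first zero of $\Delta$, there is at most one jump in $(0,x^\sharp)$.

\emph{Step 5: the sonic line is never reached.} Suppose that $x^\sharp<\infty$. The two states merge at $x^\sharp$, so $(\xi,q)$ tends to a sonic point $(\xi^\sharp,1)$ from both sides. By \eqref{weakode}, $\la x\Delta'\to-4hU^2\Pi(\xi^\sharp)$. Since $\Delta\ge0$ on both sides of $x^\sharp$, we must have $\Pi(\xi^\sharp)=0$.

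If there is no jump in $(0,x^\sharp)$, then $x^\sharp=x_s$, and this contradicts $\Pi(\xi_s)>0$. So the flow is subsonic just before $x^\sharp$. From $B(x^\sharp)>\al$ we get $\xi^\sharp<\si_0<\si_*$, and hence $\xi^\sharp=\bar\si_*<\si_*$. For $x$ slightly less than $x^\sharp$,
\[
\frac h{(1+\xi)^2}<B(x)<B(x^\sharp)=\frac h{(1+\xi^\sharp)^2}.
\]
Thus $\bar\si_*<\xi<\si_*$, so $\Pi<0$ and $Y=sK-h\Pi>0$. Then $q>1$ is increasing in $x$ and cannot tend to $1$. This contradiction shows that $x^\sharp=\infty$.

\emph{Step 6: conclusion.} The solution cannot follow the maximal extension up to $x_s$, where $\Delta$ would vanish. It therefore jumps at some $x_0<x_s$, and is classical and subsonic on $(x_0,\infty)$. By Lemma~\ref{lem:only} it lies on $\Gamma_\infty$, and $x_0=x_H$ by Proposition~\ref{prop:jump}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\emph{(i)} The profile for $\la_{std}$ was constructed in Section~\ref{sec:collapse} and Lemma~\ref{lem:origin}. The bound on $\la_{std}$ is \eqref{basic}.

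Consider any monotone collapsing profile, with any $\la>1$. Along it $q$ is strictly decreasing, so it crosses the sonic line once, at a root $\si\in(0,\xi_1)$ of $\Pi$. By Lemma~\ref{lem:local}, its two parts lie on $\Gamma_\si^+$ and $\Gamma_\si^-$. Hence $\Phi(\si)=q_1$, and $\si=\si_*$ by Proposition~\ref{prop:shoot}. The parametrisation by $x$ is determined by \eqref{sys}.

Now let $1<\la<\la_{std}$. Then $\Pi(\si_*)<0$, so $\Pi$ has roots $0<\si'<\si_*<\si''$. Let $\Omega$ be the region in $\si'<\xi\le\xi_1$ bounded above by $\Gamma_{\si'}^+$, and below by the sonic line for $\xi\le\si''$ and by $\Gamma_{\si''}^+$ for $\xi>\si''$. By Proposition~\ref{prop:shoot}, $P_1$ lies strictly between the upper and lower boundaries. The functions $X$ and $H$ are nonnegative on the lower boundary and strictly increasing in $q$, so they are positive above it.

A collapsing profile would therefore move through $\Omega$ with $\xi$ and $C$ decreasing, until it reached the sonic line. It could do so only at $\si'$, or at $\si''$ if $\si''<\xi_1$. By Lemma~\ref{lem:local} it would then coincide with $\Gamma_{\si'}^+$ or $\Gamma_{\si''}^+$, and neither of these contains $P_1$.

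\emph{(ii)} The extension is given by Lemma~\ref{lem:origin} and Proposition~\ref{prop:max}. It is maximal because $\Pi(\xi_s)\ne0$. We jump at the point $x_H$ of Proposition~\ref{prop:jump} and follow $\Gamma_\infty$, with $C<0$ and the constant factor in $x$ chosen to match. Since $0<q(x_H-)<1$, the shock is admissible and has positive strength.

The function $RU$ is continuous across both shocks and solves $\la x(\log RU)'=-n\xi$. As $\xi/x$ is analytic at $x=0$, the density is positive and finite for all $x$. We have thus obtained an entropy continuation.

As $x\to\infty$, both $\xi-\xi_\infty$ and $\zeta$ decay like a power of $x$. Therefore $Rx^{n\xi_\infty/\la}$ and $C^2x^{-2K(\xi_\infty)/\la}$ have positive limits. Since $2K(\xi_\infty)-n\xi_\infty=2$, so does $RC^2x^{-2/\la}$. This gives the stated behaviour at the centre, and the global bounds
\[
\rho\lesssim1,\qquad|u|\lesssim\frac{r^{-\mu}}{1+|x|},\qquad p\lesssim r^{-2\mu}.
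\]
To pass to the weak formulation on $\R\times\R^n$ (compare \cite{JT}), cut off a test function in $r<2\varepsilon$. The bounds show that all densities and fluxes are locally integrable. The cut-off produces errors $O(\varepsilon^{m-2\mu})$ in the mass and momentum equations, and $O(\varepsilon^{n-2\mu}|\log\varepsilon|)$ in the energy equation. They tend to zero because $\mu<m/2$.

\emph{(iii)} Proposition~\ref{prop:weak} determines $V$ and $C$, and the first equation of \eqref{J} then determines $R$. \qed

\appendix
\section{The sign of the variation}

\begin{lemma}\label{lem:poly}
Let $\si_0<\si<\xi_1$, and let $T_1,T_2$ be as in \eqref{T12}. Then $T_1>0$ and $\Sigma:=T_1+m(1-a)T_2>0$ for $\al/h\le U\le a$.
\end{lemma}

\begin{proof}
The condition $\si>\si_0$ means that $a^2<\al/h$. With \eqref{ab}, this gives
\begin{equation}\label{lower}
\ga>\frac{1+a^2}{1-a^2},\qquad b=\frac{\ga(1-a)}{\ga(1-a)+2a}>\frac{1+a^2}{1+2a+3a^2}>\frac13 .
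\end{equation}
If $\kappa\ge0$, then clearly $T_1>0$. If $\kappa<0$, then $T_1\ge n(U+\kappa)$, and
\[
-\kappa\le a-b<a-\tfrac14\le a^2<U .
\]
So $T_1>0$ in this case too.

The quadratic terms of $T_2$ cancel, so $\Sigma$ is affine in $U$. It suffices to check its sign at $U=a$ and $U=0$. Using \eqref{ab}, we find
\begin{align*}
\Sigma(a)&=a\Big[1+mb^2+mab\Big(2+2mb-\frac n\ga\Big)\Big],\\
\Sigma(0)&=\frac{mab}{\ga(1-a)}\Big[n(\ga b-a)-m\ga b(1-a)^2\Big].
\end{align*}
The first is positive because $2+2mb-n/\ga>1-m/3>0$. Since $m<n$, the bracket in the second exceeds $na\big(\ga b(2-a)-1\big)$. By \eqref{lower},
\[
\ga b(2-a)-1>\frac{(1-a)(1-2a)+a^4(5-a)}{(1-a^2)(1+2a+3a^2)} .
\]
The numerator is clearly positive for $a\le\frac12$. For $a>\frac12$ it is at least $-\frac18+\frac14$.
\end{proof}

\section{High dimensions}\label{app:dim}

\begin{proposition}
Let $m\ge4$. If $\ga$ is sufficiently large, there is no monotone collapsing profile for any $\la>1$.
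\end{proposition}

\begin{proof}
Suppose that there is one. It crosses the sonic line at a root $\si\in(0,\xi_1)$ of $\Pi$, and $\mu<m/2$ as in \eqref{basic}. The identities \eqref{E} hold for every $m$. We write them as
\[
\la xB'=2(B-\al)\Big(1+\frac kU\Big)+2\al(1-U)g(\xi),\qquad g(\xi)=1-\mu+k(2+\xi),
\]
and note that $B-\al=U^2\big(q-\al\xi(2+\xi)\big)$.

Suppose first that $g(\xi_1)<0$. Then $g<0$ along the profile. Since $B(-1)=\al$, we get $B>\al$ on $(-1,0)$, and so $\xi/q<1/(2\al)$. The proof of Lemma~\ref{lem:origin} still gives $c_1>0$ and $v_1\ge0$. Hence $\xi/q$ tends either to $\infty$ or, by \eqref{v1zero}, to $2k/\la$. But $g(0)<0$ is equivalent to $2k/\la>1/(2\al)$, so both are impossible.

Suppose next that $g(\xi_1)\ge0$. As $\ga\to\infty$, both $k$ and $\xi_1$ are $O(1/\ga)$, so $\mu\le1+O(1/\ga)$. By \eqref{ksigma}, $\ga\si\le\frac2{m-1}+O(1/\ga)$. At the sonic point, therefore, $B-\al\ge\frac13-O(1/\ga)$. Along the profile, $g\ge-k\xi_1=-O(\ga^{-2})$ and $0\le\al(1-U)<1$. For large $\ga$, it follows that $B$ increases with $|x|$ from the sonic point to $x=-1$. This contradicts $B(-1)=\al$.
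\end{proof}

\end{document}
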